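\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Sym}{Sym}
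\DeclareMathOperator{\ord}{ord}

\title{Property $N_p$ on projective toric varieties without unimodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a line bundle $L$ on a smooth complex projective toric variety of dimension $n\ge 2$ satisfies Property $N_p$ as soon as $L\cdot C\ge\max\{2n,\,n-1+p\}$ for every $T$-invariant curve $C$. This confirms the Song--Zhu conjecture for all smooth projective toric varieties and all $p>n$, and removes in this range both additional hypotheses from a theorem of Song and Wen. For toric varieties with arbitrary singularities, we show that $L\cdot C\ge\max\{4n-2,\,n+p\}$ suffices.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a globally generated line bundle on a complex projective variety $X$. The section ring $R=\bigoplus_{k\ge0}H^0(X,L^k)$ is a graded module over $S=\Sym H^0(X,L)$. Write $F_\bullet$ for its minimal graded free resolution.

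\begin{definition}
For an integer $p\ge0$, the line bundle $L$ has Property $N_p$ if $F_0=S$ and $F_i$ is a direct sum of copies of $S(-i-1)$ for $1\le i\le p$.
\end{definition}

For very ample $L$, Property $N_0$ is projective normality, and $N_1$ adds that the homogeneous ideal is generated by quadrics. The model for numerical criteria is Green's theorem that degree $2g+1+p$ suffices on a curve of genus $g$ \cite{Green}. On a smooth variety of dimension $n$, the adjoint bundle $K_X+(n+1+p)B$ has Property $N_p$ if $B$ is very ample, by Ein and Lazarsfeld \cite{EL}. Bangere and Lacini \cite{BL} extended this to ample and globally generated $B$.

On a toric variety, the best results concern powers. Hering, Schenck and Smith \cite{HSS} proved that the $d$-th power of an ample line bundle has Property $N_p$ for $d\ge n-1+p$, and Ogata \cite{Ogata} lowered this by one when $n\ge3$ and $p\ge1$. Song and Zhu predicted that divisibility can be replaced by a lower bound on degrees; see \cite[\S5]{SWZ}.

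\begin{conjecture}[Song--Zhu]\label{conj}
On a projective toric variety of dimension $n\ge2$, a line bundle having degree at least $n-1+p$ on all $T$-invariant curves satisfies Property $N_p$.
\end{conjecture}

The case of surfaces follows from work of Schenck \cite{Schenck}. For $p=0$, Gubeladze \cite{Gub} proved the statement with the bound $4n(n+1)$, which Haase and Hofmann \cite{HH} halved, and Song, Wen and Zhu \cite{SWZ} settled the case of lattice simplices. The closest earlier result is due to Song and Wen \cite{SW}. They prove Conjecture \ref{conj} for smooth $X$ under two further hypotheses: uniform unimodularity of the fan, and a bound on intersection numbers along the Thomsen stratification. The first hypothesis already excludes the Hirzebruch surface $\mathbb F_2$, and it forces the Picard number to be at most $n^2$ \cite[\S4]{SW}.

Our main result needs neither hypothesis.

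\begin{theorem}\label{thm:smooth}
Let $X$ be a smooth complex projective toric variety of dimension $n\ge2$, and let $p\ge0$. If $L$ is a line bundle on $X$ with
\[
L\cdot C\ge\max\{2n,\ n-1+p\}
\]
for every $T$-invariant curve $C$, then $L$ satisfies Property $N_p$. In particular, Conjecture \ref{conj} holds for every smooth $X$ and every $p>n$.
\end{theorem}

Smoothness can be dropped as well. For $p\ge3n-2$ the resulting bound exceeds the conjectured one by exactly one.

\begin{theorem}\label{thm:general}
Let $X$ be any complex projective toric variety of dimension $n\ge2$, and let $p\ge0$. If $L$ is a line bundle on $X$ with
\[
L\cdot C\ge\max\{4n-2,\ n+p\}
\]
for every $T$-invariant curve $C$, then $L$ satisfies Property $N_p$.
\end{theorem}

These theorems do not settle the whole conjecture. In particular, for $p\le n$ Theorem \ref{thm:smooth} gives the bound $2n$, so in that range \cite{SW} remains stronger on the varieties to which it applies.

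Our starting point is that a line bundle of degree at least $\ell$ on all invariant curves becomes an $\ell$-th power $H^\ell$ on a toric cover $Y\to X$. We show that Mumford's multiplication lemma for $H$-regular bundles survives when $H^0(Y,H^\ell)$ is replaced by the much smaller space $H^0(X,L)$ (Theorem \ref{thm:mult}). The edges of the polytope give sections of $H\boxtimes H$ vanishing on the diagonal. Their Koszul complex is not a resolution, but it shows that a section extends from the diagonal to $Y\times Y$ once it extends to a suitable thickening of the diagonal. We solve this infinitesimal problem with the residue sequence in the smooth case, and with multiplier ideals in general.

Several tools are borrowed. The induction on regularity in Section \ref{sec:Np} is modelled on \cite{HSS}. Enlarged diagonals and Galois averaging are used in \cite{BL}. The filtered Koszul complexes below are variants of the Skoda complexes of Ein and Lazarsfeld \cite[\S9.6]{Laz}. Lemma \ref{lem:cover} rests on the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}.

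\section{The Root Cover and the Edge Sections}

This section introduces the cover on which $L$ has a root, together with the sections attached to the edges of the polytope. It ends with a criterion for extending sections from the diagonal.

We work over $\CC$, toric varieties are normal, and \cite{CLS} is our general reference. Let $X$ be a projective toric variety of dimension $n\ge2$ with character lattice $M$. For a ray $\rho$ of its fan, $u_\rho$ is the primitive generator and $D_\rho$ is the invariant divisor. Fix an integer $\ell\ge1$ and a line bundle $L$ with $L\cdot C\ge\ell$ for all $T$-invariant curves $C$. Then $L$ is ample, and it comes from a lattice polytope $P\subset M_\RR$ whose edges have lattice length at least $\ell$. Put
\[
V=H^0(X,L),\qquad A=\tfrac1\ell P,\qquad M'=\tfrac1\ell M.
\]

\subsection{Regularity on the root cover}

Let $Y$ be the toric variety with the same fan as $X$ and with character lattice $M'$, and let $T'$ be its torus. The natural map $\pi\colon Y\to X$ is the quotient by the finite group $G=\operatorname{Hom}(M'/M,\CC^*)\subset T'$. The polytope $A$ has vertices in $M'$, so it defines an ample, globally generated line bundle $H$ on $Y$. We have
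\[
H^\ell=\pi^*L,\qquad V=H^0(Y,H^\ell)^G .
\]
For a vertex $a$ of $A$, let $U_a\subset Y$ be the affine chart on which the section $\chi^a$ of $H$ does not vanish.

\begin{definition}
A coherent sheaf $\cE$ on $Y$ is $r$-regular if
\[
H^i(Y,\cE\otimes H^{r-i}\otimes\cN)=0
\]
for all $i>0$ and all nef line bundles $\cN$ on $Y$.
\end{definition}

This property passes to direct summands and to twists by nef line bundles. Nef line bundles on $Y$ have no higher cohomology \cite[Theorem 9.2.3]{CLS}, so $\cO_Y$ is $n$-regular. If $\cE$ is a $0$-regular vector bundle, then
\begin{equation}\label{eq:mumford}
H^0(Y,\cE\otimes H)=\sum_{a\text{ vertex of }A}\chi^a\cdot H^0(Y,\cE).
\end{equation}
This is Mumford's lemma. Indeed, the sections $\chi^a$ have no common zero, so their Koszul complex is exact, and $H^j(\cE\otimes H^{-j})=0$ for $j>0$.

\subsection{Edge sections}

A \emph{flag} is a pair $(a,e)$, where $a$ is a vertex of $A$ and $e$ is the primitive vector of $M$ pointing along an edge that starts at $a$. The hypothesis on $L$ says that $a+e\in A$ for every flag.

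Write $x^b$ and $y^b$ for the pullbacks of $\chi^b$ from the two factors of $Y\times Y$, and set $t^b=y^b/x^b$. Each flag gives a section
\begin{equation}\label{eq:edge}
s_{a,e}=x^{a+e}y^a-x^ay^{a+e}=x^{2a+e}\,t^a\,(1-t^e)\ \in\ H^0(Y\times Y,H\boxtimes H).
\end{equation}
Let $Z$ be the common zero scheme of these sections, and set
\[
U=\bigcup_a U_a\times U_a,\qquad Z_0=Z\cap U.
\]
Let $\fa\subset\cO_U$ be the ideal of $Z_0$. For $g\in T'$, the graph $\Gamma_g=\{(x,gx)\}$ is contained in $U$, and $\Delta=\Gamma_1$ is the diagonal. Throughout, $G$ acts on the \emph{second} factor of $Y\times Y$. The sections \eqref{eq:edge} are eigenvectors for $G$ and for the diagonal action of $T'$. They vanish on $\Gamma_g$ for all $g\in G$.

\begin{lemma}\label{lem:Z0}
The following hold.
\begin{enumerate}
\item The support of $Z_0$ lies in a finite union of graphs $\Gamma_g$ with $g\in T'$. In particular, $Z_0$ is closed in $Y\times Y$.
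\item There is a $G$-equivariant isomorphism $\iota\colon \pr_1^*H^\ell|_{Z_0}\to\pr_2^*H^\ell|_{Z_0}$ which is the identity on $\Delta$.
\item If $X$ is smooth, then $Z_0=Y\times_XY$ as schemes. In this case $Z_0$ is a local complete intersection of dimension $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(x,y)\in Z\cap(U_a\times U_a)$. Then $\chi^e(x)=\chi^e(y)$ for all flags $(a,e)$. The orbit of a point of $U_a$ is determined by which of these characters vanish there. So $x$ and $y$ lie in one orbit, corresponding to a face $F\ni a$. In the torus of this orbit, $y/x$ is killed by the edge vectors of $F$ at $a$. These vectors generate a subgroup of finite index in the character lattice of the orbit, so there are only finitely many possibilities for $y/x$. Lift each of them to $T'$. The union of the resulting graphs is closed in $Y\times Y$ and lies in $U$, which proves (1).

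(2) On $U_a\times U_a$, send the generator $x^{\ell a}$ to the generator $y^{\ell a}$. This is equivariant because $\ell a\in M$. Let $a,b$ be two vertices, and let $F$ be the smallest face containing both. For a flag $(c,e)$ in $F$, the section $x^{c+e}y^c$ has no zero on $(U_a\cap U_b)^2$. Hence $t^e=1$ on the scheme $Z\cap(U_a\cap U_b)^2$. An edge path from $a$ to $b$ in $F$ expresses $\ell(b-a)$ as an integral combination of such vectors $e$. Thus $t^{\ell(b-a)}=1$ there, and the local isomorphisms glue.

(3) The characters $\chi^e$, for the $n$ flags $(a,e)$ at $a$, are coordinates on $\pi(U_a)\cong\CC^n$. Hence these $n$ flags already define $Y\times_XY$ in $U_a\times U_a$. The scheme $Y\times_XY$ is finite, flat and generically \'etale over $Y$. It is therefore reduced, and it is the union of the graphs $\Gamma_g$ with $g\in G$. So the remaining sections vanish on it as well.
\end{proof}

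\subsection{Extending sections from the diagonal}

Let $\cK_\bullet$ be the Koszul complex of all the sections \eqref{eq:edge}. Thus $\cK_0=\cO_{Y\times Y}$, and $\cK_j$ is a direct sum of copies of $H^{-j}\boxtimes H^{-j}$, placed in cohomological degree $-j$.

\begin{definition}\label{def:adm}
A chain $\cO_U=\cJ_0\supseteq\cJ_1\supseteq\dots\supseteq\cJ_m$ of $G$-stable coherent ideals is admissible if
\begin{enumerate}
\item $\fa\cJ_k\subseteq\cJ_{k+1}$ for $0\le k<m$, and $\cJ_m$ vanishes on $\Delta$;
\item $\HH^1(U,\cK'\otimes\cG)=0$ for every vector bundle $\cG$ on $U$.
\end{enumerate}
Here $\cK'\subseteq\cK|_U$ is the subcomplex with $\cK'_j=\cJ_{m-j}\cK_j$, where $\cJ_k=\cO_U$ for $k<0$.
\end{definition}

\begin{proposition}\label{prop:ext}
Assume $\ell\ge2n$. Let $\cE$ be a $0$-regular vector bundle on $Y$, put $\cG=\cE\boxtimes H^\ell$, and let $\cJ_0\supseteq\dots\supseteq\cJ_m$ be admissible. Suppose that $s\in H^0(Y,\cE\otimes H^\ell)$ is the restriction to $\Delta$ of a $G$-invariant section $\psi\in H^0(U,\cG/\cJ_m\cG)$. Then $s$ lies in the image of $H^0(Y,\cE)\otimes V$.
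\end{proposition}

\begin{proof}
We claim that each of the following maps is surjective:
\begin{multline*}
H^0(Y\times Y,\cG)\to\HH^0(Y\times Y,\cK\otimes\cG)\\
\to\HH^0(U,\cK\otimes\cG)\to\HH^0(U,(\cK/\cK')\otimes\cG).
\end{multline*}
For the first map it suffices that $H^j(\cK_j\otimes\cG)=0$ for all $j\ge1$. This is clear for $j>2n$. For $1\le j\le2n$ the bundle $H^{\ell-j}$ is nef, and the K\"unneth formula gives
\[
H^j\big((\cE\otimes H^{-j})\boxtimes H^{\ell-j}\big)=H^j(\cE\otimes H^{-j})\otimes H^0(H^{\ell-j})=0 .
\]
For the second map, apply Mayer--Vietoris to the open sets $U$ and $(Y\times Y)\setminus Z_0$, on whose intersection $\cK$ is exact. The third map is surjective by Definition \ref{def:adm}(2).

The section $\psi$ defines a class in the last group. Lift this class to $\Phi\in H^0(Y\times Y,\cG)$. Passing to the zeroth homology sheaf of $\cK/\cK'$, we obtain
\[
\Phi\equiv\psi \pmod{(\fa+\cJ_m)\cG}.
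\]
This congruence persists when $\Phi$ is replaced by its average over $G$. The average lies in $H^0(\cE)\otimes V$, and it restricts to $s$ on $\Delta$.
\end{proof}

Admissibility will be checked with the following observation.

\begin{lemma}\label{lem:lci}
Let $\mathcal C_\bullet$ be the Koszul complex of a section of a vector bundle on a complex variety $W$. Suppose that the ideal $I$ of its zero scheme is locally generated by a regular sequence, and that the zero scheme has dimension at most $m$, where $m\ge1$. Put $\mathcal C'_j=I^{m-j}\mathcal C_j$, with $I^k=\cO_W$ for $k\le0$. Then $\HH^1(W,\mathcal C'\otimes\cG)=0$ for every vector bundle $\cG$.
\end{lemma}

\begin{proof}
Away from the zero scheme, $\mathcal C'$ is exact. At a point of the zero scheme, a change of basis brings the section to the form $(f_1,\dots,f_c,0,\dots,0)$. Here the $f_i$ minimally generate $I$, and so they form a regular sequence. Then $\mathcal C'$ is a direct sum of copies of the complexes
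\[
\big(I^{m-i-j}\otimes\textstyle\bigwedge^j\cO^c\big)_j\qquad(i\ge0),
\]
where the $i$-th complex is shifted by $i$ in homological degree.

For $i<m$ this complex is exact. Indeed, it comes by flat base change from the part of total degree at least $m-i\ge1$ of the Koszul complex on the variables of $\CC[f_1,\dots,f_c]$. Hence the homology sheaves $\mathcal H_j(\mathcal C')$ vanish for $j<m$, and all of them have support of dimension at most $m$. It follows that $H^{j+1}(\mathcal H_j(\mathcal C')\otimes\cG)=0$ for every $j$, which proves the lemma.
\end{proof}

\section{A Multiplication Theorem}

We now show that the sections of $L$ alone suffice in Mumford's lemma. The smooth case is treated first, and the general case afterwards.

\begin{theorem}\label{thm:mult}
Assume that $X$ is smooth and $\ell\ge2n$, or that $X$ is arbitrary and $\ell\ge4n-2$. Then for every $0$-regular vector bundle $\cE$ on $Y$, the multiplication map
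\[
H^0(Y,\cE)\otimes V\longrightarrow H^0(Y,\cE\otimes H^\ell)
\]
is surjective.
\end{theorem}

\subsection{The smooth case}

\begin{lemma}\label{lem:omega}
Let $X$ be smooth. If a vector bundle $\cE$ on $Y$ is $r$-regular, then $\pi^*\Omega_X\otimes\cE$ is $(r+2)$-regular.
\end{lemma}

\begin{proof}
We may assume $r=0$. For a ray $\rho$, put $D'_\rho=\pi^*D_\rho$, and let $A_\rho$ be the corresponding facet of $A$. Let $h_\rho$ be the affine function with linear part $u_\rho$ that vanishes on $A_\rho$. A section $\chi^b$ of $H$ vanishes on the scheme $D'_\rho$ exactly when $h_\rho(b)\ge1$.

If a vertex $a$ is not on $A_\rho$, then some flag $(a,e)$ has $\langle e,u_\rho\rangle\le-1$. Since $a+e\in A$, we get $h_\rho(a)\ge1$. Thus
\begin{equation}\label{eq:far}
\chi^a|_{D'_\rho}=0\quad\text{for every vertex }a\notin A_\rho ,
\end{equation}
and $\chi^a$ generates $H(-D'_\rho)$ on $U_a$. If $a\in A_\rho$ and $(a,e)$ is the flag leaving $A_\rho$, then $\chi^{a+e}$ generates $H(-D'_\rho)$ on $U_a$. So $H(-D'_\rho)$ is nef. It follows that $\cE(-D'_\rho)$ is $1$-regular, and hence that $\cE|_{D'_\rho}$ is $0$-regular.

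Since $\pi$ is flat, the residue sequence \cite[Theorem 8.1.4]{CLS} pulls back to an exact sequence
\[
0\to\pi^*\Omega_X\to M\otimes\cO_Y\to\bigoplus_\rho\cO_{D'_\rho}\to0,
\]
in which $e\in M$ maps to $(\langle e,u_\rho\rangle)_\rho$. It gives at once
\[
H^i(\pi^*\Omega_X\otimes\cE\otimes H^{2-i}\otimes\cN)=0\quad\text{for }i\ge2\text{ and }\cN\text{ nef}.
\]
For $i=1$, we absorb $\cN$ into $\cE$. We must then prove that
\[
M\otimes H^0(\cE\otimes H)\to\bigoplus_\rho H^0\big((\cE\otimes H)|_{D'_\rho}\big)
\]
is surjective. Fix $\rho$. Every section on $D'_\rho$ lifts to $Y$, because $H^1(\cE\otimes H(-D'_\rho))=0$. By \eqref{eq:mumford} and \eqref{eq:far}, the summand of index $\rho$ is therefore spanned by the restrictions of the sections $\chi^as$, where $a\in A_\rho$ is a vertex and $s\in H^0(\cE)$.

Let $(a,e)$ be the flag leaving $A_\rho$, and consider the image of $e\otimes\chi^as$. Its component at $\rho$ is $\chi^as|_{D'_\rho}$. Its component at $\rho'\ne\rho$ is zero: if $a\in A_{\rho'}$ then $\langle e,u_{\rho'}\rangle=0$, and otherwise \eqref{eq:far} applies. This proves surjectivity.
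\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult} for smooth $X$ and $\ell\ge2n$]
By Lemmas \ref{lem:Z0}(3) and \ref{lem:lci}, the ideals $\cJ_k=\fa^k$, for $0\le k\le n$, form an admissible chain.

Let $\cI$ be the ideal of the graph of $\pi$ in $Y\times X$, so that $\cI^k/\cI^{k+1}=\Sym^k\pi^*\Omega_X$. View a section $s\in H^0(\cE\otimes H^\ell)$ as a section of $\cE\boxtimes L$ on this graph. The bundle $\Sym^k\pi^*\Omega_X\otimes\cE$ is a direct summand of $(\pi^*\Omega_X)^{\otimes k}\otimes\cE$, so it is $2k$-regular by Lemma \ref{lem:omega}. As $\ell\ge2n$, we get
\[
H^1(Y,\Sym^k\pi^*\Omega_X\otimes\cE\otimes H^\ell)=0\qquad(1\le k\le n-1).
\]
Hence $s$ lifts to a section of $\cE\boxtimes L$ modulo $\cI^n$. Its pullback by $1\times\pi$ is a $G$-invariant section of $\cE\boxtimes H^\ell$ modulo $\fa^n$. Proposition \ref{prop:ext} now applies.
\end{proof}

\subsection{The general case}

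In this subsection $X$ is arbitrary, $m=2n-1$, and $\ell\ge2m$. The powers of $\fa$ will be replaced by multiplier ideals.

Choose a log resolution $\mu\colon W\to Y\times Y$ of the toric boundary and of the closed subscheme $Z_0$, given by blowing up an ideal cosupported on their union. Let $\Xi$ be the reduced preimage of the boundary, and let $E=\mu^{-1}(Z_0)$ be the scheme-theoretic preimage. Then $\Xi+E$ is a divisor with simple normal crossing support. Let $\omega$ be an invariant volume form on $T'\times T'$, and take $K_W=\operatorname{div}(\omega)$. For integers $k\ge0$, define
\[
\cJ_k=\mu_*\cO_W(K_W+\Xi-kE)\big|_U .
\]
A wedge product of forms $d\log f$ has at most a simple pole along any prime divisor. Hence $K_W+\Xi$ is effective. It is also $\mu$-exceptional, so $\cJ_0=\cO_U$.

For a divisorial valuation $\nu=c\cdot\ord_D$ with $c>0$, put $\alpha(\nu)=c\,(1+\ord_D\omega)\ge0$. A regular function $f$ on an open subset of $U$ lies in $\cJ_k$ if and only if
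\begin{equation}\label{eq:val}
\nu(f)+\alpha(\nu)\ge k\,\nu(\fa)
\end{equation}
for every divisorial valuation $\nu$ centered on that open set, \emph{with strict inequality when the center meets $T'\times T'$}. For the divisors of $W$ this is the definition. For other valuations it follows because a section of $\omega_W(\Xi)$ has at most a simple pole along any divisor over $W$, and has no pole unless the center lies in $\Xi$.

This description shows that $\cJ_k$ is stable under $G$ and under the diagonal torus. The order of vanishing along $\Delta$ has $\alpha=n$ and $\nu(\fa)\ge1$. Since $m\ge n$, the ideal $\cJ_m$ vanishes on $\Delta$.

We use two forms of Kawamata--Viehweg vanishing; see \cite[\S1-2]{KMM} and \cite[\S9.1]{Laz}.
\begin{itemize}
\item If $\Lambda$ is a $\mu$-ample $\QQ$-divisor with simple normal crossing support, then $R^i\mu_*\cO_W(K_W+\lceil\Lambda\rceil)=0$ for $i>0$.
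\item Let $D$ be a divisor on a smooth projective variety $W'$. Suppose $D\equiv B+\Lambda$, where $\Lambda$ is an ample $\QQ$-divisor and $B$ is a simple normal crossing $\QQ$-divisor with coefficients in $[0,1]$. Then $H^i(W',K_{W'}+D)=0$ for $i>0$.
\end{itemize}
Coefficients equal to $1$ are allowed in the second form, since a small multiple of $B$ can be moved into $\Lambda$.

\begin{lemma}\label{lem:KV}
The chain $\cJ_0\supseteq\dots\supseteq\cJ_m$ is admissible, and
\[
H^1\big(U,(\cJ_k/\cJ_m)\otimes\pr_2^*H^\ell\big)=0\qquad(0\le k\le m).
\]
\end{lemma}

\begin{proof}
Take an ample effective Cartier divisor $D_0$ whose support is the boundary of $Y\times Y$. Take also an effective divisor $E'$, supported on $\Xi+E$, such that $-E'$ is $\mu$-ample. For small rational $\varepsilon,\varepsilon'>0$, the divisor
\[
\Theta=\varepsilon(\mu^*D_0-\varepsilon'E')
\]
is ample and satisfies $\lceil\Theta\rceil=\Xi$. For real $c\ge0$, set
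\[
\cL_c=\cO_W(K_W+\lceil\Theta-cE\rceil).
\]
For an integer $k$ we have $\cL_k=\cO_W(K_W+\Xi-kE)$. Since $-E$ is $\mu$-nef, $R^i\mu_*\cL_k=0$ for $i>0$.

Let $\mathcal C$ be the restriction of $\mu^*\cK$ to $\mu^{-1}(U)$. It is a Koszul complex whose zero scheme is the Cartier divisor $E$, of dimension $m$. Form $\mathcal C'$ as in Lemma \ref{lem:lci}. The terms of $\mathcal C'\otimes\cL_0$ have no higher direct images, and their direct images are the terms of $\cK'$. So Lemma \ref{lem:lci} gives
\[
\HH^1(U,\cK'\otimes\cG)=\HH^1\big(\mu^{-1}(U),\mathcal C'\otimes\cL_0\otimes\mu^*\cG\big)=0 .
\]
The inclusions $\fa\cJ_k\subseteq\cJ_{k+1}$ are clear, so the chain is admissible.

Let $H_1,H_2$ be the pullbacks of $H$ to $W$ from the two factors, written additively. It remains to show that $H^1(W,(\cL_k/\cL_m)(\ell H_2))=0$. The sheaf $\cL_c$ jumps at finitely many rational numbers $c\in(k,m]$. Just before such a $c$ it equals $\cL_c(\Sigma)$, where $\Sigma$ is the sum of the components of $E$ along which $\Theta-cE$ has an integral coefficient. Add the components of $\Sigma$ one at a time. In this way $(\cL_k/\cL_m)(\ell H_2)$ is filtered by line bundles on components $E_i$ of $E$. By adjunction, each of them is numerically
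\[
K_{E_i}+B|_{E_i}+(\Theta+\ell H_2-cE)|_{E_i},
\]
where $B$ is supported on $\Xi+E$, has coefficients in $[0,1]$, and does not contain $E_i$.

By Lemma \ref{lem:Z0}(1), $E_i$ maps into a graph $\Gamma_g$, so $H_1|_{E_i}\equiv H_2|_{E_i}$. Therefore
\[
(\ell H_2-cE)|_{E_i}\equiv c\,(H_1+H_2-E)|_{E_i}+(\ell-2c)H_2|_{E_i}.
\]
The edge sections generate $H_1+H_2-E$ on $\mu^{-1}(U)$, and $\ell\ge2m\ge2c$. So this class is nef. As $\Theta$ is ample, every graded piece has vanishing $H^1$.
\end{proof}

The next lemma is the key property of these ideals: they are stable under the retraction $(x,y)\mapsto(x,x)$.

\begin{lemma}\label{lem:retract}
Let $a$ be a vertex of $A$, and let $f\in\Gamma(U_a\times U_a,\cJ_k)$. Then the function $f_0(x,y)=f(x,x)$ also lies in $\Gamma(U_a\times U_a,\cJ_k)$.
\end{lemma}

\begin{proof}
Translate $P$ so that $a=0$. The sections \eqref{eq:edge} are then functions generating $\fa$ on $U_0\times U_0$. We may assume that $f$ is an eigenvector of the diagonal torus, so that $f=x^wh(t)$ for a Laurent polynomial $h$. Then $f_0=h(1)x^w$, and we may assume $h(1)\ne0$.

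Let $\nu=\ord_D$ be centered on $U_0\times U_0$. We must verify \eqref{eq:val} for $f_0$. This is automatic if $\nu(\fa)=0$, so assume $r:=\nu(\fa)>0$. The linear function $\xi(b)=\nu(x^b)$ is nonnegative on $A$. Give each flag the weight
\[
\gamma(b,e)=r-\xi(2b+e),
\]
and call the flag \emph{light} if its weight is positive.

\textbf{Step 1: Every light flag satisfies $\nu(1-t^e)\ge\gamma(b,e)$.}
By \eqref{eq:edge},
\[
\nu(t^b)+\nu(1-t^e)\ge\gamma(b,e),
\]
so it suffices to prove $\nu(t^b)=0$. Suppose that this holds for some light flag $(b,e)$. Then $\nu(1-t^e)>0$, so $\nu(t^e)=0$. Hence $\nu(t^{b'})=0$ also at the other endpoint $b'$ of that edge.

Now take any light flag. Orient its edge as a flag $(b_1,e_1)$ with $\xi(e_1)\ge0$. Since the edge has length at least one, reorienting does not decrease the weight, so $(b_1,e_1)$ is light. The vertex $0$ minimizes $\xi$ on $A$, so there is an edge path from $0$ to $b_1$ along which $\xi$ is nondecreasing. Each flag $(b_2,e_2)$ along this path is light, because
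\[
\xi(2b_2+e_2)\le2\xi(b_1)\le\xi(2b_1+e_1)<r .
\]
Starting from $\nu(t^0)=0$, we proceed along the path and then along $e_1$. This gives $\nu(t^b)=0$ at both endpoints $b$ of the given edge.

\textbf{Step 2: A lower bound for $\alpha(\nu)$.}
List the light flags by decreasing weight, and keep each vector that is linearly independent of the earlier ones. This produces independent vectors $v_1,\dots,v_d\in M$ with weights $\gamma_1,\dots,\gamma_d$. For every light flag $(b,e)$, the vector $e$ is a rational combination of those $v_i$ with $\gamma_i\ge\gamma(b,e)$.

Up to a constant, $\omega$ is the wedge product of the forms $d\log t^{v_i}$ and of $2n-d$ further forms $d\log$. Moreover,
\[
d\log t^{v_i}=-\frac{1-t^{v_i}}{t^{v_i}}\;d\log(1-t^{v_i}),\qquad \nu(t^{v_i})=0 .
\]
Hence, by Step 1,
\begin{equation}\label{eq:alpha}
\alpha(\nu)\ge\sum_i\nu(1-t^{v_i})\ge\sum_i\gamma_i .
\end{equation}

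\textbf{Step 3: Comparison with a monomial valuation.}
Use $(x,t)$ as coordinates on $T'\times T'$. The functions $1-t^{v_i}$ are part of a system of local coordinates at $t=1$. If $\xi\ne0$, write $\xi=c\,\xi_0$ with $\xi_0$ primitive and $c>0$, and add to the $x$-torus the toric divisor of $\xi_0$. Let $\nu'$ be the monomial valuation with weight $c$ along this divisor, if it is present, and with weights $\gamma_i$ along the divisors $t^{v_i}=1$. We take it along the stratum that passes through $t=1$. If $\xi=0$, all flags are light, so $\nu'$ is nontrivial in every case. It is divisorial because its weights are integers.

By construction,
\[
\nu'(x^b)=\nu'(y^b)=\xi(b),\qquad \nu'(h)=0,\qquad \alpha(\nu')=\sum_i\gamma_i .
\]
The toric divisor contributes nothing to $\alpha(\nu')$, since $\omega$ has a simple pole along it. The first equality shows that $\nu'$ is centered on $U_0\times U_0$.

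For a light flag $(b,e)$, the function $1-t^e$ lies, near $t=1$, in the ideal generated by the $1-t^{v_i}$ with $\gamma_i\ge\gamma(b,e)$. So $\nu'(s_{b,e})\ge r$. For the other flags this inequality holds because $\xi(2b+e)\ge r$. Thus $\nu'(\fa)\ge r$. Using \eqref{eq:alpha}, and then \eqref{eq:val} for $f$ and $\nu'$, we obtain
\[
\nu(f_0)+\alpha(\nu)\ge\xi(w)+\sum_i\gamma_i=\nu'(f)+\alpha(\nu')\ge k\,\nu'(\fa)\ge kr .
\]
If the center of $\nu$ meets the torus, then $\xi=0$. In that case the center of $\nu'$ meets the torus too, and the inequality is strict.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult} for $\ell\ge4n-2$]
Let $\cI_k\subseteq\cO_Y$ be the image of $\cJ_k$ under restriction to $\Delta$. Then $\cI_0=\cO_Y$ and $\cI_m=0$. We claim that every $f\in H^0(Y,\cI_k\otimes H^\ell)$ is the restriction of a $G$-invariant section of $(\cJ_k/\cJ_m)\otimes\pr_2^*H^\ell$. We argue by descending induction on $k$, the case $k=m$ being trivial.

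By Lemma \ref{lem:retract}, $\pr_1^*f$ is a section of $\cJ_k\otimes\pr_1^*H^\ell$, and it is $G$-invariant. The quotient $\cJ_k/\cJ_{k+1}$ is an $\cO_{Z_0}$-module. So the isomorphism $\iota$ of Lemma \ref{lem:Z0}(2) turns the class of $\pr_1^*f$ into an invariant section of $(\cJ_k/\cJ_{k+1})\otimes\pr_2^*H^\ell$. By Lemma \ref{lem:KV} and averaging, this section lifts to an invariant section $\psi$ of $(\cJ_k/\cJ_m)\otimes\pr_2^*H^\ell$. Since $\iota$ is the identity on $\Delta$, the difference $f-\psi|_\Delta$ lies in $H^0(\cI_{k+1}\otimes H^\ell)$. The induction hypothesis applies to it, and the claim follows.

Take $k=0$, and multiply the lift of $f$ by $\pr_1^*s$, where $s\in H^0(\cE)$. Proposition \ref{prop:ext} then shows that every product $sf$ with $f\in H^0(H^\ell)$ lies in the image of $H^0(\cE)\otimes V$. By repeated use of \eqref{eq:mumford}, these products span $H^0(\cE\otimes H^\ell)$.
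\end{proof}

\section{Property $N_p$}\label{sec:Np}

With Theorem \ref{thm:mult} in hand, we prove the two results of the introduction. Let $M_L$ be the kernel of the evaluation map $V\otimes\cO_X\to L$, and put $\cM=\pi^*M_L$. There is an exact sequence
\begin{equation}\label{eq:kernel}
0\to\cM\to V\otimes\cO_Y\to H^\ell\to0 .
\end{equation}

We use the standard criterion in terms of $M_L$; see \cite[\S1]{EL}. The group $\operatorname{Tor}^S_i(R,\CC)_{i+j}$ is the cokernel of
\[
\textstyle\bigwedge^{i+1}V\otimes H^0(L^{j-1})\to H^0(\bigwedge^iM_L\otimes L^j),
\]
so it embeds in $H^1(\bigwedge^{i+1}M_L\otimes L^{j-1})$. Exterior powers are direct summands of tensor powers, and $\cO_X$ is a direct summand of $\pi_*\cO_Y$. Hence $L$ satisfies $N_p$ provided that
\begin{equation}\label{eq:criterion}
H^1(Y,\cM^{\otimes q}\otimes H^{k\ell})=0\qquad\text{for }1\le q\le p+1\text{ and }k\ge1 .
\end{equation}

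\begin{lemma}\label{lem:step}
Under the hypotheses of Theorem \ref{thm:mult}, if a vector bundle $\cE$ on $Y$ is $r$-regular, then $\cM\otimes\cE$ is $(r+1)$-regular.
\end{lemma}

\begin{proof}
Let $\cN$ be nef. The bundle $\cE'=\cE\otimes H^r\otimes\cN$ is $0$-regular, and we must show that $H^i(\cM\otimes\cE'\otimes H^{1-i})=0$ for $i\ge1$. For $i=1$ this follows from \eqref{eq:kernel}, Theorem \ref{thm:mult} and $H^1(\cE')=0$. For $i\ge2$ the group lies in an exact sequence between $H^{i-1}(\cE'\otimes H^{\ell+1-i})$ and $V\otimes H^i(\cE'\otimes H^{1-i})$, both of which vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $\ell=\max\{4n-2,n+p\}$. Since $\cO_Y$ is $n$-regular, Lemma \ref{lem:step} shows that $\cM^{\otimes q}$ is $(n+q)$-regular. So $H^1(\cM^{\otimes q}\otimes H^j)=0$ for $j\ge n+q-1$. As $\ell\ge n+p$, this gives \eqref{eq:criterion}.
\end{proof}

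For smooth varieties, the induction can be started one step lower.

\begin{proposition}\label{prop:base}
If $X$ is smooth, $X\not\cong\PP^n$ and $\ell\ge2n$, then $\cM$ is $n$-regular.
\end{proposition}

The proof needs two lemmas from convex geometry. For a basis $J$ of a lattice, write $\Box(J)=\sum_{e\in J}[0,e]$. When $X$ is smooth, the edge vectors at a vertex $a$ of $A$ form a basis $J_a$ of $M$.

\begin{lemma}\label{lem:cube}
If $X$ is smooth and $X\not\cong\PP^n$, then $\Box(J_a)\subseteq(n-1)(A-a)$ for every vertex $a$.
\end{lemma}

\begin{proof}
Suppose that all two-dimensional faces at $a$ are triangles. Then $a$ and its $n$ neighbours are pairwise adjacent. The graph of $A$ is connected and $n$-regular, so $A$ is a simplex and $X\cong\PP^n$. Hence some two-dimensional face $F\ni a$ is not a triangle.

Choose coordinates on $F$ in which $a=0$ and the edge vectors $e_1,e_2$ at $a$ are the standard basis. The neighbours of $a$ in $F$ are $(l_1,0)$ and $(0,l_2)$, with $l_i\ge1$. By smoothness, the other edge vectors of $F$ at these vertices are $(c_1,1)$ and $(1,c_2)$, for integers $c_1,c_2$. If both $c_i$ are negative, convexity gives $l_1\ge|c_1|l_2$ and $l_2\ge|c_2|l_1$. Then $c_1=c_2=-1$ and $l_1=l_2$, so $F$ is a triangle. Thus we may assume $c_1\ge0$. The point $(1,1)$ then lies between the points $(0,1)$ and $(l_1+c_1,1)$ of $F$.

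Therefore $A-a$ contains $e_1+e_2$, as well as $0$ and all elements of $J_a$. So each vertex of $\Box(J_a)$ is a sum of $n-1$ points of $A-a$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $J_1,\dots,J_r$ be bases of a lattice $\Lambda$, and let $\lambda_i\ge0$ with $\sum_i\lambda_i=1$. Then every translate of $\sum_i\lambda_i\Box(J_i)$ in $\Lambda_\RR$ contains a point of $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ has rank $d\ge1$. Fix a basis $e_1,\dots,e_d$, and put $e_0=e_1+\dots+e_d$. The conclusion is preserved under limits of the weights. So we may assume that each of the $d+1$ bases obtained by omitting one of $e_0,\dots,e_d$ occurs among the $J_i$ with positive weight.

On the space of Euclidean norms for which $\Lambda$ has covolume one, consider the function
\[
\phi=\sum_i\lambda_i\sum_{e\in J_i}\log|e| .
\]
Each inner sum is nonnegative by Hadamard's inequality. So on a sublevel set of $\phi$, all the sums $\sum_{j\ne k}\log|e_j|$ are bounded, and hence all the $|e_j|$ are bounded. Thus the sublevel sets are compact, and $\phi$ attains its minimum.

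At a minimizing norm, consider the self-adjoint operator
\[
z\longmapsto\sum_i\lambda_i\sum_{e\in J_i}\frac{(z,e)}{|e|^2}\,e .
\]
The first variation of $\phi$ vanishes, so this operator is orthogonal to all trace-free self-adjoint operators. Its trace is $d$, so it is the identity. If $z$ is shortest in its class modulo $\Lambda$, then $|(z,e)|\le|e|^2/2$ for all $e\in\Lambda$. Hence
\[
z\in\sum_i\lambda_i\sum_{e\in J_i}[-e/2,e/2].
\]
This set is a translate of $\sum_i\lambda_i\Box(J_i)$, and it meets every class modulo $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Let $\cN$ be nef. For $2\le i\le n$, the vanishing of $H^i(\cM\otimes H^{n-i}\otimes\cN)$ follows from \eqref{eq:kernel}, because $H^{n-i}\otimes\cN$ is nef. For $i=1$, let $B$ be the polytope of $H^{n-1}\otimes\cN$. We must show that every $w\in(P+B)\cap M'$ lies in $(P\cap M)+B$.

For a vertex $a$ of $A$, let $b_a$ be the corresponding vertex of $B$. Both $P$ and $B$ have $(n-1)A$ as a Minkowski summand, so Lemma \ref{lem:cube} gives
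\begin{equation}\label{eq:boxes}
\ell a+\Box(J_a)\subseteq P,\qquad b_a+\Box(J_a)\subseteq B .
\end{equation}
Write $P+B=\{z: g_\rho(z)\ge0\text{ for all }\rho\}$, where $g_\rho$ is affine with linear part $u_\rho$ and vanishes on a facet. Let $D$ be the associated $\QQ$-divisor on $X$. Its degree on every invariant curve is at least $\ell+n-1>n+1$. Put $c_\rho=\min\{1,g_\rho(w)\}$.

Fujino's cone theorem \cite[Theorem 0.1]{Fujino} says that, for rational numbers $c_\rho\in[0,1]$, every extremal ray of the cone of curves of $X$ is spanned by an invariant curve $C$ with $\sum_\rho c_\rho D_\rho\cdot C\le n+1$. Hence $D-\sum_\rho c_\rho D_\rho$ is ample. Its polytope
\[
Q=\{z:g_\rho(z)\ge c_\rho\text{ for all }\rho\}
\]
thus has the same normal fan as $A$, and its vertices are
\[
q_a=\ell a+b_a+\sum_{e\in J_a}c_{\rho(a,e)}\,e .
\]
Here $\rho(a,e)$ labels the facet at $a$ from which $e$ points away.

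The point $w$ belongs to $Q$ and lies on all facets of $Q$ with $c_\rho<1$. Let $F$ be the face of $A$ corresponding to the intersection of these facets, with $F=A$ if there are none. Then $w=\sum_{a\in F}\lambda_aq_a$ is a convex combination over the vertices $a$ of $F$. Let $J_{a,F}\subseteq J_a$ consist of the edge vectors of $F$ at $a$. It is a basis of the lattice of vectors of $M$ parallel to $F$, and $c_{\rho(a,e)}=1$ for $e\in J_{a,F}$.

The affine span of $\ell F$ contains a point of $M$. So Lemma \ref{lem:cover} provides a point
\[
u=\sum_{a\in F}\lambda_a\Big(\ell a+\sum_{e\in J_{a,F}}\theta_{a,e}\,e\Big)\in M,\qquad 0\le\theta_{a,e}\le1 .
\]
By \eqref{eq:boxes}, we have $u\in P$ and $w-u\in\sum_a\lambda_a(b_a+\Box(J_a))\subseteq B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
If $X\cong\PP^n$, then $L=\cO(d)$ with $d\ge n-1+p$, and the theorem of \cite{HSS} quoted in the introduction applies. Otherwise take $\ell=\max\{2n,n-1+p\}$. By Proposition \ref{prop:base} and Lemma \ref{lem:step}, $\cM^{\otimes q}$ is $(n+q-1)$-regular for every $q\ge1$. So $H^1(\cM^{\otimes q}\otimes H^j)=0$ for $j\ge n+q-2$. As $\ell\ge n-1+p$, this gives \eqref{eq:criterion}.
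\end{proof}

The degrees of $L$ on the invariant curves are the lattice lengths of the edges of $P$. So both theorems translate into statements about polytopes.

\begin{corollary}
Let $P$ be a lattice polytope of dimension $n\ge2$, all of whose edges have lattice length at least $\ell$, and let $L$ be the associated line bundle over $\CC$.
\begin{enumerate}
\item If $P$ is smooth and $\ell\ge2n$, then $L$ satisfies Property $N_{\ell-n+1}$.
\item If $\ell\ge4n-2$, then $L$ satisfies Property $N_{\ell-n}$.
\end{enumerate}
\end{corollary}

\section{Open Questions}

Two gaps separate these results from Conjecture \ref{conj}.

The first concerns small values of $p$. Proposition \ref{prop:ext} uses the terms $\cK_j$ up to $j=\dim(Y\times Y)=2n$, and it needs $H^{\ell-j}$ to have no higher cohomology. This is the source of the bound $2n$. Under the hypotheses of \cite{SW}, the diagonal has a suitable resolution of length $n$, and this loss does not occur.

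\begin{problem}
Does Conjecture \ref{conj} hold for all smooth projective toric varieties when $1\le p\le n$?
\end{problem}

The second concerns singularities. The proof of Theorem \ref{thm:general} gives the conjectured bound $\ell=n-1+p$ whenever $p\ge3n-1$ and $\cM$ is $n$-regular. However, $\cM$ need not be $n$-regular. For example, let $A$ be the standard simplex and let $\ell>n$. Then the point $(1-\frac1\ell,\dots,1-\frac1\ell)$ lies in $P+(n-1)A$ but not in $(P\cap M)+(n-1)A$. Only the $G$-invariant part of \eqref{eq:criterion} is needed for Property $N_p$, and our induction does not exploit this.

\begin{problem}
Can $n+p$ be replaced by $n-1+p$ in Theorem \ref{thm:general}?
\end{problem}

\end{document}
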